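# Elliptic units and the Vandiver conjecture

Claude

*Autonomous unpublished manuscript*

Given an odd prime $p$, write $C^{(j)}$ for the $\omega^j$-eigenspace in the $p$-primary class group of $\mathbb Q(\mu_p)$, where $\omega$ is the cyclotomic character. Vandiver's conjecture predicts that $C^{(p-n)}=0$ for every odd $n$. For odd $n\ge3$, this group is nonzero exactly when $p$ divides the order of $K_{2n-2}(\mathbb Z)$. Kurihara [Ku] settled the case $n=3$ through this link, and the vanishing of $K_8(\mathbb Z)$ [DEKM] settles $n=5$.

For general odd $n$, Soulé [S1] proved that $C^{(p-n)}=0$ when $p>v(n)$, with $\log v(n)\le n^{224n^4}$. His estimate for $K$-groups was extended to number fields in [S2] and [BEH]. The sharpest version, due to de la Torre Durán [T], gives $\log v(n)\le \exp(O(n^2\log n))$. These works count cells in the quotient of a symmetric space. Their bounds are doubly exponential in $n$, and they omit the primes below a threshold which grows with $n$.

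We prove that, for every odd $n\ge3$,
$$\operatorname{card}K_{2n-2}(\mathbb Z)\le 20^{\,n^3}.$$
One can therefore take $v(n)=20^{n^3}$. Since the bound concerns the whole order, it also applies to the product of all the primes $p$ with $C^{(p-n)}\ne0$.

The proof works for every field contained in an abelian extension of $\mathbb Q(i)$. For an abelian number field $L$ of conductor $h$, and any $n\ge 3$, it gives
$$\log\operatorname{card}_5K_{2n-2}(\mathcal O_L)\le 8h^4n^3\log(h+2),$$
where $\operatorname{card}_5$ is the order of the part prime to $30$.

We replace the homology of $SL_N(\mathbb Z)$, with $N$ large, by modular symbols of weight $n$ for $GL_2(\mathbb Z[i])$. These need only about $n^2$ generators. Steinberg symbols of elliptic units send them to étale cohomology. The main point is that this map is onto, up to local terms, with no hypothesis on $p\ge7$ or on class numbers. To see it, we apply a Kolyvagin derivative to one entry of a symbol of auxiliary level, and then lower the level.

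Maps from modular symbols to $K_2$ go back to Busuioc [Bu] and Sharifi [Sh], and to Goncharov [G] for $\mathbb Z[i]$. Our construction adapts the trace-fixed method of Sharifi and Venkatesh [SV]. That method was carried over to imaginary quadratic fields, in weight two, by Lecouturier, Sharifi, Shih and Wang [LSSW], which is the closest earlier work; see also [CV] and [X]. We also borrow the smoothing of Eisenstein cocycles [CD], Soulé's twisting of units [S3], the derivative operator [Ko], [Ru], Sinnott's proof of Washington's theorem [Si], and Gabber's lemma [S1].

Section 1 bounds the torsion in a module of modular symbols. Section 2 maps this module to cohomology, and Section 3 shows that the image is large (Theorem 1). Section 4 gives the bounds for $K$-groups (Theorems 2 and 3) and for the Vandiver conjecture (Theorem 4).

## 1. Modular symbols over the Gaussian integers

**1.1.** Let $F=\mathbb Q(i)$, $\mathcal O=\mathbb Z[i]$ and $c=1+i$. An element of $\mathcal O$ is *odd* if it is prime to $c$. By a *form* we mean $l=ax_1+bx_2$, with $a,b\in\mathcal O$ coprime. It is *good* if it is congruent to $x_1$ or $x_2$ modulo $c$, and *bad* otherwise. A *good basis* is a pair of good forms with unit determinant.

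Let $\Sigma\subset M_2(\mathcal O)$ consist of the matrices congruent modulo $c$ to a permutation matrix, and let $\Gamma=\Sigma\cap GL_2(\mathcal O)$. The good bases are the pairs of rows of the elements of $\Gamma$.

Let $\mathcal C$ be the set of good forms up to units. The monoid $\Sigma$ acts on $\mathcal C$ on the right, $[l]g$ being the class of a form proportional to $l\circ g$. Let $\Delta\subset\mathbb Z[\mathcal C]$ be the subgroup of degree zero, and put $D_0=[x_1]-[x_2]$.

**Lemma 1.** *Let $l,l^*$ be good forms with $r=\det(l,l^*)\neq0$. There are forms $l=l_0,\dots,l_s$, with $[l_s]=[l^*]$ and $s\le|r|^2$, such that each $(l_j,l_{j+1})$ is a good basis in which the coordinates of $l$ and $l^*$ have modulus at most $|r|^3$. If $|r|^2=5$, then $s=3$ and these coordinates have modulus at most $\sqrt5$.*

*Proof.* Put $r_j=\det(l_j,l^*)$. If $r_j\ne0$, choose a good form $l_{j+1}$ with $\det(l_j,l_{j+1})=1$. Then
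$$l^*=-r_{j+1}l_j+r_jl_{j+1}.$$
The lattice $c\mathcal O$ has covering radius one. So, after adding a multiple of $cl_j$ to $l_{j+1}$, we have $|r_{j+1}|\le|r_j|$. Since $l^*$ is good, exactly one of $r_j,r_{j+1}$ is odd, and the inequality is strict. Hence $r_s=0$ for some $s\le|r|^2$.

Put $q_j=\det(l,l_j)$. Then $l=q_{j+1}l_j-q_jl_{j+1}$ and $r=r_jq_{j+1}-r_{j+1}q_j$. It follows that $|q_{j+1}|\le|q_j|+|r|$, which gives the general bound.

If $|r|^2=5$, the numbers $|r_j|^2$ are $5$, then $4$ or $2$, then $1$, then $0$. We get $|q_1|=1$, $|q_3|=\sqrt5$ and $|q_2|\le(1+\sqrt5)/\sqrt2$. As $|q_2|^2$ is an integer, it is at most $5$. q.e.d.

**1.2.** Consider the cycle of good forms $x_1+a(x_2-x_1)$, for $a=0,1,1+i,i$. Let $\gamma_1,\dots,\gamma_4\in\Gamma$ have as rows its four pairs of consecutive terms. Their entries have modulus at most $\sqrt2$. Let $\gamma_0$ be the matrix exchanging the two coordinates.

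**Lemma 2.** *For any right $\Gamma$-module $W$, the map $w\mapsto D_0\otimes w$ identifies $(\Delta\otimes W)_\Gamma$ with the quotient of $W$ by the elements*
$$w-wt\quad(t\in\Gamma\text{ diagonal}),\qquad w+w\gamma_0,\qquad \sum_{j=1}^4w\gamma_j^{-1}.\tag{1}$$

*Proof.* Consider the graph whose vertices are all forms up to units and whose edges are the bases. It is the one-skeleton of the tessellation of hyperbolic space by ideal octahedra [Cr]. So each of its cycles is a sum of triangles.

Every triangle has exactly one bad vertex. The neighbours of a bad vertex $b$ are the forms $l+ab$, $a\in\mathcal O$, for any one neighbour $l$. They make up a square grid.

Write a cycle with good vertices as a sum of triangles. The triangles through $b$ add up to a cycle in this grid, hence to a sum of unit squares. Each such square is a $\Gamma$-translate of the cycle above. The good vertices are connected by Lemma 1. Therefore $\Delta$ is generated by the oriented good edges $D_0\gamma$, subject to reversal and to the squares. This gives (1). q.e.d.

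**1.3.** Fix an integer $n\ge3$, a nonzero $f\in c^3\mathcal O$, and a prime $\pi\in\mathcal O$ not dividing $f$. Put
$$d=n-2,\qquad \nu=|f|^2/8,\qquad N=|\pi|^2\ge5.$$
Let $V$ be the module of polynomials over $\mathcal O$ which are homogeneous of degree $d$ in $(x_1,x_2)$ and of degree $d$ in $(\bar x_1,\bar x_2)$.

Let $\widehat{\mathcal O}$ be the profinite completion of $\mathcal O$, and let $U(m)$ be the group of its units congruent to $1$ modulo $m$. Let $\mathcal X$ be the set of $x\in\widehat{\mathcal O}^2$ congruent to $(1,1)$ modulo $c$. A *box* is a set
$$X=U(f)x+cf\,\widehat{\mathcal O}^2,\qquad x\in\mathcal X.$$
It consists of the classes of $x$ and $x+(f,f)$ modulo $cf$, so there are $32\nu^2$ boxes. Put $X^\dagger=X+(f,0)$.

Let $W$ be the direct sum of copies $X\otimes V$ of $V$, one for each box. A matrix $g\in\Sigma$ with determinant prime to $f$ acts on $W$ by
$$(X\otimes P)g=g^{-1}X\otimes P\circ g,\qquad g^{-1}X=\{x\in\widehat{\mathcal O}^2: gx\in X\}.$$
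Each of the $N+1$ submodules of $\mathcal O^2$ with quotient $\mathcal O/\pi$ is of the form $g\mathcal O^2$, with $g\in\Sigma$ unique modulo $\Gamma$. The sum of these $g$ is the Hecke operator $T$ on $(\Delta\otimes W)_\Gamma$. Put
$$T'=T-1-N^{d+1}\langle\pi\rangle,\qquad \langle\pi\rangle(X\otimes P)=\pi^{-1}X\otimes P.$$
We define $Q$ as the quotient of $(\Delta\otimes W)_\Gamma$ by the image of $T'$ and by the elements $D\otimes(X\otimes P+X^\dagger\otimes P)$.

**Proposition 1.** *We have $\operatorname{card}Q_{\rm tors}\le b^{\,2\nu^2(n-1)^2}$, where $b=N^{4n-5}$. When $N=5$ one can take $b=20^{n-1}$.*

*Proof.* The diagonal matrices in $\Gamma$ and the operation $\dagger$ generate a group of order $32$, which acts freely on the boxes. By Lemma 2, $Q$ is thus generated over $\mathcal O$ by $\nu^2(n-1)^2$ elements $D_0\otimes X\otimes P$, with $P$ a monomial. Any other element of this shape is a unit multiple of one of them.

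Measure a relation by the sum of the moduli of its coefficients. If the entries of $g$ have modulus at most $\beta$, then $P\circ g$ has size at most $(2\beta)^{2d}$ for every monomial $P$. So the relations (1), applied to monomials, have size at most $4\cdot8^d$.

Let $g$ be one of the matrices defining $T$. By Lemma 1, $D_0g$ is a sum of at most $N$ terms $D_0\gamma$, where the entries of $g\gamma^{-1}$ have modulus at most $N^{3/2}$. (If a row of $g$ is divisible by $\pi$, one term suffices, with $g\gamma^{-1}$ diagonal.) In the coinvariants, $D_0\gamma\otimes wg=D_0\otimes wg\gamma^{-1}$. The relations coming from $T'$ therefore have size at most
$$(N+1)N(4N^3)^d+1+N^{d+1}\le N^{4d+3}.$$
When $N=5$, the last assertion of Lemma 1 improves this to $18\cdot20^d+1+5^{d+1}\le20^{d+1}$.

By Gabber's lemma ([S1], Lemma 1), the quotient of $\mathbb Z^r$ by vectors of Euclidean length at most $b\ge 1$ has torsion of order at most $b^r$. We apply it with $r=2\nu^2(n-1)^2$. q.e.d.

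**1.4.** The next statement is of Manin–Drinfeld type.

**Proposition 2.** *Let $l,l'$ be good forms, $X$ a box, and $P\in V$ a polynomial vanishing on $\ker l$ and on $\ker l'$. Then $([l]-[l'])\otimes X\otimes P$ is a torsion element of $Q$.*

*Proof.* We show that any $\mathcal O$-linear map $\Phi:Q\to\mathbb C$ kills this element. Let $W^*=\operatorname{Hom}_{\mathcal O}(W,\mathbb C)$. We view $\Phi$ as a $\Gamma$-invariant element of $\operatorname{Hom}(\Delta,W^*)$. The exact sequence
$$0\to W^*\to\operatorname{Hom}(\mathbb Z[\mathcal C],W^*)\to\operatorname{Hom}(\Delta,W^*)\to0$$
attaches to it a class in $H^1(\Gamma,W^*)$, which is killed by $T'$.

We claim that the eigenvalues of $T$ on $H^1(\Gamma,W^*)$ have modulus at most $(N+2)N^{d/2}$. This number is less than $N^{d+1}-1$, and $\langle\pi\rangle$ has finite order and commutes with $T$. So the claim implies that the class vanishes, and $\Phi$ extends to an invariant functional on $\mathbb Z[\mathcal C]\otimes W$.

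The restriction of this functional to $[l]\otimes X\otimes V$ is invariant under a lattice in the unipotent group fixing $l$, hence under the whole group. It is therefore a multiple of evaluation at a vector of $\ker l$. (For $l=x_1$, the images of $x_1\partial_{x_2}$ and $\bar x_1\partial_{\bar x_2}$ contain all monomials except $x_2^d\bar x_2^d$.) The same holds for $l'$, and the proposition follows.

To prove the claim, regard hyperbolic space as the set of positive Hermitian forms $h$ on $\mathbb C^2$ of determinant one, with $h\cdot g=h\circ g/|\det g|$. Let $y(h)^{-1}$ be the minimum of $h$ on $\mathcal O^2-\{0\}$. The norm $\sup_{h(x)=1}|P(x)|$ on polynomials, summed over the boxes, gives a dual norm on $W^*$. It satisfies $\|g\mu\|_h=|\det g|^d\|\mu\|_{h\cdot g}$.

Every class in $H^1(\Gamma,W^*)$ is represented by a closed invariant $1$-form $\varphi$ with
$$\|\varphi\|_h=O(1+y(h)).\tag{2}$$
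Indeed, by averaging, we may pass to a deep congruence subgroup. Take coordinates $(z,y)$ at a cusp. The cohomology of a lattice of translations with values in $\operatorname{Sym}^d\otimes\overline{\operatorname{Sym}}{}^d$ is spanned by the translation-invariant forms with values $v_-\otimes\bar v_+\,dz$ and $v_+\otimes\bar v_-\,d\bar z$ at $z=0$. Here $v_\pm$ are the highest and lowest weight vectors (see [H]). The real diagonal torus fixes both tensors, so these forms have norm proportional to $y$. Changing $\varphi$ by an exact form near each cusp gives (2).

Let $x$ be a minimal vector of $h$. Any vector of $\mathcal O^2$ not proportional to $x$ has $h\ge1$. One of the $N+1$ lattices $g\mathcal O^2$ contains $x$, and for it $y(h\cdot g)\le N^{1/2}y(h)$. For the others, $y(h\cdot g)\le N^{1/2}(1+y(h)/N)$. Hence $\tilde y=y+N^{3/2}$ satisfies
$$\sum_g\tilde y(h\cdot g)\le(N+2)\,\tilde y(h).$$
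So $T$ has norm at most $(N+2)N^{d/2}$ for the norm $\sup_h\|\varphi\|_h/\tilde y(h)$. Integration over a compact cycle is continuous for this norm, and the claim follows. q.e.d.

## 2. Symbols of elliptic units

**2.1.** Let $E$ be the elliptic curve $\mathrm y^2=\mathrm x^3-\mathrm x$ over $F$. It has complex multiplication by $\mathcal O$ and good reduction outside $c$. The nonzero point of $E[c]$ is $t_0=(0,0)$. The function $\theta=\mathrm x^2$ has divisor $4(t_0)-4(0)$, and
$$\theta(iu)=\theta(u),\qquad\theta(u+t_0)=\theta(u)^{-1},\qquad\prod_{t\in E[a]}\theta(u+t)=\theta(au)\quad(a\text{ odd}).\tag{3}$$
For the last formula, the product of the $\mathrm x(u+t)$ has the same divisor as $\mathrm x(au)$. Translation by $t_0$ sends $\mathrm x$ to $-1/\mathrm x$, which shows that their ratio is $\pm1$.

Identify $E_{\rm tors}$ with $F/\mathcal O$. We use the following facts on complex multiplication ([dS], Chapter II). The group $\operatorname{Gal}(\overline F/F)$ acts on $E_{\rm tors}$ through a surjection onto $U(c^3)$, and the cyclotomic character is the norm. If $c^3\mid m$, the field $F_m=F(E[m])$ is the ray class field modulo $m$, with Galois group $U(c^3)/U(m)$. The inertia group at an odd prime $v$ is the image of $\mathcal O_v^*$. An odd prime not dividing $m$ splits completely in $F_m$ if and only if it has a generator congruent to $1$ modulo $m$.

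**2.2.** Forms define maps $E^2\to E$, and elements of $\Sigma$ define isogenies of $E^2$. We normalize tame symbols by $\partial_v\{a,b\}=\bar a^{\,v(b)}$ when $a$ is a unit at $v$.

**Proposition 3.** *There is a unique homomorphism $\Theta:\Delta\to K_2(F(E^2))[1/10]$ such that $\Theta([l]-[l'])=\{\theta\circ l,\theta\circ l'\}$ for every good basis. For $g\in\Sigma$ it satisfies*
$$g_*\Theta(Dg)=\Theta(D).\tag{4}$$

*Proof.* Let $\mathcal F$ be the subgroup fixed by the transfers $[3]_*$ and $[-3]_*$. It is stable under every $g_*$. By (3) and the projection formula, it contains the symbols in the statement.

We first show that the tame symbol $\partial$ is injective on $\mathcal F$. Its kernel on $K_2(F(E^2))$ is $CH^2(E^2,2)$, on which Chow correspondences act. Write the diagonal of $E$ as a sum of orthogonal idempotents $e_0+e_1+e_2$, with $e_0=\{0\}\times E$ and $e_2=E\times\{0\}$. For $a\in\mathbb Z$, the graph of $[a]$ is linearly equivalent to $a^2e_0+ae_1+e_2$. So $[a]_*$ acts by $a^{4-j-j'}$ on the image of $e_j\otimes e_{j'}$.

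The image of $e_2\otimes e_2$ is zero, as this projector factors through $CH^0(F,2)=0$. Any other component of a fixed element is killed by $3^s-1$ and $(-3)^s-1$ for some $s$ with $1\le s\le4$, hence by $80$. This proves injectivity.

Given a good form $l$, complete it to a good basis $(l,l')$. Let $\varrho(l)$ consist of the function $(\theta\circ l')^4$ on the curve $l=0$ and the function $(\theta\circ l')^{-4}$ on the curve $l=t_0$. The form $l'$ is unique up to units and multiples of $cl$, so $\varrho(l)$ depends only on $[l]$. We have
$$\partial\{\theta\circ l,\theta\circ l'\}=\varrho(l)-\varrho(l').$$
By Lemma 1 there is thus a unique map $\Theta:\Delta\to\mathcal F$ with $\partial\Theta=\varrho$, and it has the required values.

For (4) it is enough to check that $g_*\varrho([l]g)=\varrho(l)$. Choose a good basis $(l_1,l_1')$ with $[l_1]=[l]g$. Then $l\circ g=al_1$ and $l'\circ g=bl_1+a'l_1'$, with $a,a'$ odd and $b\in c\mathcal O$. For $t\in E[c]$, the isogeny $g$ maps the curve $l_1=t$ onto the curve $l=t$. In the coordinates $l_1'$ and $l'$ this map is multiplication by $a'$, and we conclude by (3). q.e.d.

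**2.3.** Put $L=F_f$. Fix a prime $p\ge7$, an integer $k\ge1$, and a root of unity $\zeta$ of order $p^k$. Let $\omega$ denote the action of Galois on $\zeta$. For a finite abelian extension $K$ of $F$, let $S$ be the set of primes dividing $pf$, and let $\mathcal O_{K,S}=\mathcal O_K[1/pf]$. Define
$$A=H^2(\mathcal O_{L,S},\mathbb Z/p^k(n)).$$

The group $K_2(\mathcal O_{K,S})$ is the kernel in $K_2(K)$ of the tame symbols outside $S$. Tate's isomorphism
$$\operatorname{ch}:K_2(\mathcal O_{K,S})/p^k\to H^2(\mathcal O_{K,S},\mathbb Z/p^k(2))$$
commutes with transfers ([Ta]; [W], Chapter VI).

Suppose that $K\supset L$, that $a\in K_2(\mathcal O_{K,S})$, and that $\beta\in\mathcal O\otimes\mu_{p^k}^{\otimes d}$ is fixed by $\operatorname{Gal}(\overline K/K)$. With $K^\circ=K\cap L(\zeta)$, put
$$[a,\beta]_K=\operatorname{cor}_{K^\circ/L}\big(\operatorname{ch}(\mathrm N_{K/K^\circ}a)\cup\beta\big)\in\mathcal O\otimes A.$$
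This pairing is Galois equivariant. For $K'\supset K$, $a\in K_2(\mathcal O_{K',S})$ and $\beta$ as above, the projection formula gives
$$[a,\beta]_{K'}=[\mathrm N_{K'/K}a,\beta]_K.\tag{5}$$

Call $m\in\mathcal O$ a *level* if $m=cfm'$ with $m'$ odd and $p^k\mid m$. Let $x\in\mathcal X$ and $u=x/m\in E[m]^2$. For a good form $l$, the $c$-primary part of $l(u)$ is not in $E[c]$. So $\theta(l(u))$ is defined, and it is a unit outside $c$. Thus $\Theta(D)$ has a value
$$\Theta(D)(u)\in K_2(\mathcal O_{L(u),S})[1/10].$$
This value is well defined, because $K_2$ of a local ring of $E^2$ injects into $K_2$ of its fraction field ([Q], §7, Theorem 5.11).

Let $X\subset\mathcal X$ be stable under $U(f)$ and a union of classes modulo some level $m$. For $D\in\Delta$ and $P\in V$, put
$$I(D,X,P)=\sum_x\big[\Theta(D)(x/m),\,P(x)\zeta^{\otimes d}\big]_{L(x/m)},$$
where $x$ runs over the $U(f)$-orbits of $X$ modulo $m$. The identity $P(\alpha x)=(\alpha\bar\alpha)^dP(x)$ shows that each term is defined and depends only on the orbit. The expression $I$ is additive in $X$.

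**Proposition 4.** *The element $I(D,X,P)$ does not depend on $m$, and*
$$I(D,gX,P)=I(Dg,X,P\circ g)\qquad(g\in\Sigma).\tag{6}$$
*Restricted to boxes, $I$ induces an $\mathcal O$-linear map $Q\to\mathcal O\otimes A$.*

*Proof.* Transfers along finite étale maps commute with base change. So the value of $g_*\Theta(D)$ at a point is the sum of the norms of the values of $\Theta(D)$ at the closed points of the fibre.

For odd $a$, the fibre of $[a]$ above $x/m$ consists of the points $y/am$ with $y\equiv x$ modulo $m$. For these, $P(y)\equiv P(x)$ modulo $p^k$. Hence (4) and (5) show that $m$ and $am$ give the same result.

Let $g'=\det(g)g^{-1}\in\Sigma$. By (4), $g'_*\Theta(D)=\Theta(Dg)$. The fibre of $g'$ above $x/m$ consists of the points $y/(m\det g)$ with $y\in g(x+m\widehat{\mathcal O}^2)$. For these, $P(y)\equiv P(gx)$ modulo $p^k$. This proves (6), and in particular the invariance under $\Gamma$.

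The matrices defining $T$ satisfy the identity of characteristic functions
$$\sum_g\mathbf 1_{g\widehat{\mathcal O}^2}=\mathbf 1_{\widehat{\mathcal O}^2}+N\,\mathbf 1_{\pi\widehat{\mathcal O}^2}.$$
Multiply it by $\mathbf 1_X$, for a box $X$, and apply (6). Since $P\circ\pi=N^dP$, we get $I\circ T'=0$.

Finally, translation by $(m/c,0)$ sends $X$ to $X^\dagger$ and preserves $P$ modulo $p^k$. It adds $(t_0,0)$ to $x/m$, which inverts exactly one entry of each symbol $\{\theta\circ l,\theta\circ l'\}$. So $I(D,X^\dagger,P)=-I(D,X,P)$. q.e.d.

**2.4.** Let $B\subset\mathcal O\otimes A$ be the $\mathcal O$-module spanned by the elements
$$\big[\{\theta(u_1),\theta(u_2)\},\zeta^{\otimes d}\big]_{F_m},\tag{7}$$
where $m$ is any level and $u_1,u_2$ are points of exact order $m$. It is stable under $\operatorname{Gal}(L/F)$.

**Proposition 5.** *We have $B\subset I(Q_{\rm tors})$.*

*Proof.* Write $m=cfm'$ and $u_j=x_j/m$, with $x_j\in\widehat{\mathcal O}^*$. Let $X=U(f)x+m\widehat{\mathcal O}^2$, and let $P$ be the monomial $y\mapsto y_1^d\,\bar y_2^{\,d}$. Since $P(x)$ is a unit modulo $p^k$, the element (7) is a unit multiple of $I(D_0,X,P)$.

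Put $b=x_2/x_1$. The set $X$ consists of those $y$ such that
$$y_1\equiv x_1\pmod f,\qquad y_2\equiv by_1\pmod m,$$
and such that $y_1$ is divisible by none of the primes which divide $m'$ but not $f$. For a squarefree product $a$ of these primes, let $Y_a$ be defined by the two congruences and the condition $a\mid y_1$. Then $\mathbf 1_X=\sum_a\mu(a)\mathbf 1_{Y_a}$.

Choose $b'\in c\mathcal O$ with $b'\equiv b$ modulo $m'$, and define $g_a\in\Sigma$ by
$$g_a(s_1,s_2)=(as_1,\ b'as_1+m's_2).$$
Then $Y_a=g_aX_a$, where $X_a$ is given by
$$as_1\equiv x_1\pmod f,\qquad s_2\equiv\frac{b-b'}{m'}\,as_1\pmod{cf}.$$
Since $(b-b')/m'$ is odd, $X_a$ is a box. By (6),
$$I(D_0,X,P)=\sum_a\mu(a)\,I(D_0g_a,X_a,P\circ g_a).$$
As $d\ge1$, the polynomial $P\circ g_a$ vanishes on the kernels of both rows of $g_a$. Proposition 2 therefore applies to every term. q.e.d.

## 3. Ideal classes

**3.1.** Let $K$ be a finite abelian extension of $F$ containing $\zeta$. Given a divisor $\mathfrak a=\sum a_vv$ of $\mathcal O_{K,S}$, choose $\gamma\in K_2(K)$ with $\partial_v\gamma=\zeta^{a_v}$ for all $v\notin S$. Let $\delta(\mathfrak a)$ be the class of $p^k\gamma$ in $K_2(\mathcal O_{K,S})/p^k$. The map $\delta$ kills principal divisors and commutes with norms. Also $\sigma\delta(\mathfrak a)=\omega(\sigma)\delta(\sigma\mathfrak a)$ for $\sigma\in\operatorname{Gal}(K/F)$.

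By the snake lemma, the image of $\delta$ is the kernel of the map to $K_2(K)/p^k$. Tate's description of the latter group by the Brauer group gives an exact sequence ([Ta], §6; [Ke], §3)
$$\operatorname{Pic}(\mathcal O_{K,S})\xrightarrow{\ \delta\ }K_2(\mathcal O_{K,S})/p^k\to\bigoplus_{v\in S}\mu_{p^k}\to\mu_{p^k}\to0.\tag{8}$$

Put $m_0=cfp^k$ and $K_0=F_{m_0}$. Let $A_0\subset A$ be the group of elements $[\delta(\mathfrak a),\zeta^{\otimes d}]_{K_0}$.

**Lemma 3.** *For any choice of the exponents $k=k(p)$,*
$$\prod_{p\ge7}\operatorname{card}(A/A_0)\le(8\nu+1)^{9\nu(n-1)}.$$

*Proof.* Let $G=\operatorname{Gal}(K_0/L)$ and $R=\mathbb Z/p^k(n-1)$. The extension $K_0/L$ is unramified outside $S$, and corestriction is onto in the top degree $2$. So $A/A_0$ is a quotient of the $G$-coinvariants of $\operatorname{coker}\delta\otimes\mu_{p^k}^{\otimes d}$. By (8),
$$\operatorname{card}(A/A_0)\le\operatorname{card}H_1(G,R)\cdot\prod_v\operatorname{card}R_{G_v},$$
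where $v$ runs over the primes of $L$ dividing $pf$ and $G_v$ is the decomposition group.

The $p$-part of $G$ is generated by two elements, so the same holds for $H_1(G,R)$. This group is killed by $\operatorname{card}R_G$, because $G$ is abelian and acts trivially on its homology. Its order is thus at most $(\operatorname{card}R_G)^2$.

If $v\nmid p$, then $\operatorname{card}R_{G_v}$ divides $(\operatorname{card}k_v)^{n-1}-1$, where $k_v$ is the residue field. Since $[L:F]\le\nu$, these factors contribute at most $(8\nu)^{\nu(n-1)}$ to the product over all $p$.

If $v\mid p$, the cyclotomic character takes on $G_v$ every unit value congruent to $1$ modulo $8\nu$. One of the integers $1\pm8\nu$ is prime to $p$. So $\operatorname{card}R_{G_v}$ and $\operatorname{card}R_G$ divide
$$w=\big((1+8\nu)^{n-1}-1\big)\big((1-8\nu)^{n-1}-1\big).$$
We have $0<|w|\le(8\nu+1)^{2(n-1)}$, and there are at most $2\nu$ primes $v\mid p$. The whole product is therefore at most $|w|^{2\nu+2}(8\nu)^{\nu(n-1)}$, which gives the lemma. q.e.d.

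**3.2.** We next show that enough elliptic units are not $p$-th powers. Let $q=2+i$, so that $\mathcal O_q^*=\mu_4\times(1+5\mathbb Z_5)$. Fix a prime $\mathfrak p$ of $F$ above $p$. Let $\iota\in U(f)$ have component $1+f$ at $c$ and $1$ elsewhere. On a point whose exact order is a level, $\iota$ acts as translation by $t_0$. All characters below take values in $\overline{\mathbb F}_p^{\,*}$.

**Lemma 4.** *Let $\eta$ be a character of $\operatorname{Gal}(K_0/F)$ which is nontrivial on $\mathcal O_{\mathfrak p}^*$ and satisfies $\eta(\iota)=-1$. Let $m$ be the product of $m_0$ and a power of $q$, and let $r$ be its valuation at $q$. Let $\epsilon$ be a character of $\mathcal O_q^*$ of order $5^{r-1}$, and $u$ a point of exact order $m$. If $r$ is large enough in terms of $m_0$ and $\eta$, then*
$$\xi(\eta\epsilon,u)=\sum_{\sigma\in\operatorname{Gal}(F_m/F)}\eta\epsilon(\sigma)\otimes\theta(\sigma u)$$
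*is nonzero in $\overline{\mathbb F}_p\otimes F_m^*$.*

*Proof.* Let $m_1$ be obtained from $m$ by lowering the exponent of $\mathfrak p$ to one. The character $\eta\epsilon$ is trivial on the $p$-group $\operatorname{Gal}(F_m/F_{m_1})$. By (3), $\xi$ is the image of the analogous element of order $m_1$. The kernel of $F_{m_1}^*/p\to F_m^*/p$ is $\operatorname{Hom}(\operatorname{Gal}(F_m/F_{m_1}),\mu_p)$. The element $\iota$ acts trivially on this kernel, and by $-1$ on our element. We may therefore replace $m$ by $m_1$.

Write $u=z+w+y$, where $w$ has order $\mathfrak p$, $y$ has order $q^r$, and $z$ has order prime to $\mathfrak pq$. Let $H$ be the factor of the Galois group at the primes other than $\mathfrak p$ and $q$. Assume that $\xi=0$.

Let $\mathbb F$ be a finite field containing $\mu_5$ and the values of $\eta$, and let $5^s$ exactly divide $\operatorname{card}\mathbb F^*$. The trace from $\mathbb F(\mu_{5^{r-1}})$ to $\mathbb F$ kills the $5$-power roots of unity of order greater than $5^s$. It multiplies the others by a power of $5$. Apply it to the coefficients of $\xi$. Only those $\sigma$ whose component at $q$ lies in $\mu_4\times(1+q^{r-s}\mathcal O_q)$ remain.

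For large $r$, the character $\eta$ is trivial on $1+q^{r-s}\mathcal O_q$, and the orbit of $y$ under this group is $y+E[q^s]$. We obtain
$$\sum_{\alpha,\alpha',\beta,t}\eta(\alpha\alpha'\beta)\,\epsilon'(t)\otimes\theta\big(\alpha z+\alpha'w+\beta(y+t)\big)=0.\tag{9}$$
Here $\alpha\in H$, $\alpha'\in(\mathcal O/\mathfrak p)^*$, $\beta\in\mu_4\subset\mathcal O_q^*$ and $t\in E[q^s]$. The function $\epsilon':E[q^s]\to\mathbb F^*$ satisfies $\epsilon'(0)=1$.

Fix a place of $\overline F$ above $\mathfrak p$, with residue field $\overline{\mathbb F}_p$, and put $e=\operatorname{card}(\mathcal O/\mathfrak p)-1$. The formal group of $E$ at $\mathfrak p$ is a Lubin–Tate group. It has a parameter $Z$ on which $\alpha'\in\mu_e\subset\mathcal O_{\mathfrak p}$ acts by $Z\mapsto\alpha'Z$. The completed ring of integers of $F_m$ is $\mathcal R[Z(w)]$, with $\mathcal R$ unramified. Modulo $p$ it is $(\mathcal R/p)[Z]/Z^e$.

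By the hypothesis on $\eta$, there is an integer $j$, with $1\le j<e$, such that $\eta(\alpha')\alpha'^j=1$ for all $\alpha'$. To a local unit $G(Z(w))$, with $G\in\mathcal R[[Z]]$, attach the coefficient of $Z^j$ in $ZG'/G$ modulo $p$. This is Kummer's logarithmic derivative. It is a well defined homomorphism which kills $p$-th powers, and we extend it by sending $Z(w)$ to zero.

If $v$ has order prime to $\mathfrak p$ and is not in $E[c]$, this homomorphism sends $\theta(v+\alpha'w)$ to $\alpha'^j\theta_j(v)$. Here $\theta_j(v)$ is the coefficient of $Z^j$ in $Z\frac{d}{dZ}\log\theta(v+Z)$. It is a rational function on the reduction of $E$, regular outside $E[c]$, and $\theta_j(v+t_0)=-\theta_j(v)$.

The function $\theta_j$ has a pole at the origin. Indeed, if $Z'$ is the parameter of $v$, then $\theta(v+Z)$ is $(Z+Z')^{-4}$ times a unit power series. So $\theta_j$ has polar part $4(-1/Z')^j$.

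It follows from (9) that the reduction of $y$ is a zero of the rational function
$$\Lambda(v)=\sum_{\alpha,\beta,t}\eta(\alpha\beta)\,\epsilon'(t)\,\theta_j\big(\alpha z+\beta(v+t)\big).$$
Reduction is injective on torsion prime to $\mathfrak p$. So a term of $\Lambda$ can have a pole at $v=-z$ only if $t=0$ and $(\alpha-\beta)z\in E[c]$. The second condition forces $\beta\equiv\alpha\equiv1$ modulo $c^3$. Hence $\beta=1$, and $\alpha$ is $1$ or $\iota$. These two terms add up to $2\theta_j(z+v)$, so $\Lambda\ne0$.

There are finitely many possible $z$ and $\epsilon'$, independently of $r$. The corresponding functions $\Lambda$ have finitely many zeros. None of these zeros has order $q^r$ when $r$ is large, which is a contradiction. q.e.d.

**3.3.** Let $m$ be a level and $K=F_m$. Let $\lambda\equiv1$ modulo $m$ be a prime element of $\mathcal O$, and put $M=|\lambda|^2-1$. For a prime $v\mid\lambda$ of $K$ and a $v$-unit $a$, define $\log_va\in\mathbb Z/p^k$ by
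$$a^{M/p^k}\equiv\zeta^{\log_va}\pmod v.$$

**Proposition 6.** *There is a generator $\alpha$ of $(\mathcal O/\lambda)^*$ such that, for all $u_1,u_2$ of exact order $m$, the divisor*
$$\mathfrak a=\sum_{v\mid\lambda}\frac{\log_v\theta(u_1)\,\log_v\theta(u_2)}{\log_v\alpha}\;v,$$
*with coefficients taken modulo $p^k$, satisfies $[\delta(\mathfrak a),\zeta^{\otimes d}]_K\in B$.*

*Proof.* The field $K'=F_{m\lambda}$ is cyclic of degree $M$ over $K$. It is totally ramified at the primes $v\mid\lambda$, and unramified at the other primes outside $S$. Let $\tau$ generate its Galois group, and write $\mathrm N=\mathrm N_{K'/K}$.

Choose $t\ne0$ in $E[\lambda]$ and put $a_j=\theta(u_j+t)$. By (3),
$$\mathrm Na_j=\theta(\lambda u_j)/\theta(u_j)=1.$$
If $v'$ is the prime of $K'$ above $v\mid\lambda$, then $t$ reduces to zero at $v'$. So $a_j\equiv\theta(u_j)$ modulo $v'$.

Consider the element
$$\kappa=\sum_{j=0}^{M-1}j\,\mathrm N\{a_1,\tau^ja_2\}\in K_2(\mathcal O_{K,S}).$$
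Each $\{a_1,\tau^ja_2\}$ is a symbol of level $m\lambda$ as in (7). By (5), $[\kappa,\zeta^{\otimes d}]_K$ lies in $B$.

By Hilbert's Theorem 90, $a_2=\tau\beta/\beta$ for some $\beta\in K'^*$. Then $\prod_j(\tau^ja_2)^j=\beta^M/\mathrm N\beta$. Since $\mathrm N\{a_1,\mathrm N\beta\}=\{\mathrm Na_1,\mathrm N\beta\}=0$, we get
$$\kappa=M\gamma,\qquad\gamma=\mathrm N\{a_1,\beta\}.$$

Let $v\notin S$ be prime to $\lambda$. As $a_2$ is a unit outside $c$, the element $\beta$ has the same valuation at all primes above $v$. So $\partial_v\gamma$ is a power of the reduction of $\mathrm Na_1$, and it is trivial.

For $v\mid\lambda$ we have $\partial_v\gamma=\theta(u_1)^{v'(\beta)}$. Let $\alpha$ be the residue class of $\tau\varpi/\varpi$, where $\varpi$ is a uniformizer at $v'$. It generates $(\mathcal O/\lambda)^*$, and it does not depend on $v$ because $K'/F$ is abelian. Reducing $a_2=\tau\beta/\beta$ gives $\theta(u_2)\equiv\alpha^{v'(\beta)}$ modulo $v$. Thus $v'(\beta)\equiv\log_v\theta(u_2)/\log_v\alpha$ modulo $p^k$.

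The tame symbols of $(M/p^k)\gamma$ are therefore those prescribed by $\mathfrak a$. So $\kappa$ represents $\delta(\mathfrak a)$. q.e.d.

**3.4. Theorem 1.** *For all $p\ge7$ and $k\ge1$, we have $\mathcal O\otimes A_0\subset B\subset I(Q_{\rm tors})$.*

*Proof.* The second inclusion is Proposition 5. Suppose that the first fails. Take a simple quotient of $(\mathcal O\otimes A_0)/(B\cap(\mathcal O\otimes A_0))$ over the commutative ring $\mathcal O[\operatorname{Gal}(L/F)]$. It gives a nonzero additive map $\Psi:A_0\to\overline{\mathbb F}_p$ which vanishes on $B\cap A_0$. Moreover $\Psi\circ\sigma=\chi_0(\sigma)\Psi$ for some character $\chi_0$ of $\operatorname{Gal}(L/F)$.

Put $\chi=\chi_0^{-1}\omega^{n-2}$. It is a character of $\operatorname{Gal}(K_0/F)$, and $\chi(\iota)=1$. Choose a character $\eta$ with $\eta(\iota)=-1$, whose restriction to $\mathcal O_{\mathfrak p}^*$ is neither trivial nor that of $\chi$. This is possible since $(\mathcal O/\mathfrak p)^*$ has order at least $6$.

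Lemma 4 applies to both $\eta$ and $\chi\eta^{-1}$. So we can choose $m$, $\epsilon$ and $u$ such that
$$\xi_1=\xi(\eta\epsilon,u)\ne0,\qquad\xi_2=\xi(\chi\eta^{-1}\epsilon^{-1},u)\ne0.$$
Let $K=F_m$, and define $\psi(\mathfrak a)=\Psi([\delta(\mathfrak a),\zeta^{\otimes d}]_K)$ on $\operatorname{Pic}(\mathcal O_{K,S})$. The degree of $K/K_0$ is prime to $p$, so $\psi\ne0$ by (5). Also $\psi(\sigma\mathfrak a)=\chi_0\omega^{1-n}(\sigma)\psi(\mathfrak a)$.

By class field theory and Kummer theory, $\psi(v)$, $\log_v\xi_1$ and $\log_v\xi_2$ are the values at the Frobenius of $v$ of three nonzero homomorphisms $\operatorname{Gal}(\overline K/K)\to\overline{\mathbb F}_p$. Here $\log_v$ is reduced modulo $p$ and extended linearly. As $p>2$, the three kernels do not cover the group. By Chebotarev's theorem there is a prime $v\notin S$ of degree one, not dividing $m$, at which all three values are nonzero. It lies above a prime $\lambda\equiv1$ modulo $m$.

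Apply Proposition 6 to $u_1=u$ and $u_2=\rho u$, where $\rho\in\operatorname{Gal}(K/F)$. The primes above $\lambda$ are the $\sigma^{-1}v$, and $\log_{\sigma^{-1}v}a=\omega(\sigma)^{-1}\log_v\sigma a$. Since $\Psi$ vanishes on $B\cap A_0$, we get
$$\frac{\psi(v)}{\log_v\alpha}\sum_\sigma\chi(\sigma)\log_v\theta(\sigma u)\,\log_v\theta(\sigma\rho u)=0.$$
Multiply by $\eta\epsilon(\rho)$ and sum over $\rho$. The result is $\psi(v)\log_v\xi_1\,\log_v\xi_2=0$, which contradicts the choice of $v$. q.e.d.

## 4. $K$-groups and the Vandiver conjecture

**4.1.** For a number field $L'$, an odd prime $p$ and $n\ge2$, the group $K_{2n-2}(\mathcal O_{L'})$ is finite. By the theorem of Rost and Voevodsky, its $p$-part is $H^2(\mathcal O_{L'}[1/p],\mathbb Z_p(n))$ ([W], VI.8). We keep the notation $f,\nu,N$ of 1.3.

**Theorem 2.** *Let $n\ge3$, and let $L'$ be a subfield of the ray class field of $\mathbb Q(i)$ modulo $f$. Then*
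$$\operatorname{card}_5K_{2n-2}(\mathcal O_{L'})\le N^{4\nu^2n^3}.$$
*When $f=c^3$, the bound $20^{n^3}$ holds. If $L'$ is abelian over $\mathbb Q$ with conductor $h$, then*
$$\log\operatorname{card}_5K_{2n-2}(\mathcal O_{L'})\le8h^4n^3\log(h+2).$$

*Proof.* Restriction to $L'(i)$ is injective on odd torsion, so we may assume that $L'\supset F$. For $p\ge7$, the localization sequence embeds $H^2(\mathcal O_{L'}[1/p],\mathbb Z_p(n))$ in $H^2(\mathcal O_{L',S},\mathbb Z_p(n))$. By corestriction, the latter is a quotient of $H^2(\mathcal O_{L,S},\mathbb Z_p(n))$. This finite group equals $A$ when $k$ is large.

By Theorem 1, $\mathcal O\otimes A_0$ is a subquotient of the $p$-part of $Q_{\rm tors}$. The module $Q$ does not depend on $p$ or $k$. Therefore
$$\prod_{p\ge7}(\operatorname{card}A_0)^2\le\operatorname{card}Q_{\rm tors}.$$
Proposition 1 and Lemma 3 now give
$$\operatorname{card}_5K_{2n-2}(\mathcal O_{L'})\le b^{\,\nu^2(n-1)^2}(8\nu+1)^{9\nu(n-1)}.\tag{10}$$
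The first bound follows, because $8\nu+1\le N^{2\nu}$ and $(4n-5)(n-1)^2+18(n-1)\le4n^3$.

When $f=c^3$ we have $\nu=1$, and we take $\pi=2+i$. Since $9^9<20^7$, the right side of (10) is at most
$$20^{(n-1)^3+7(n-1)}\le20^{n^3}.$$

For the last assertion take $f=\operatorname{lcm}(h,c^3)$. Then $\mu_h\subset F_f$ and $\nu\le h^2$. Choose $\pi$ dividing whichever of $h+1$ and $h+2$ is odd, so that $N\le(h+2)^2$. q.e.d.

**4.2.** For every odd prime $p$ one has ([Ku], §1)
$$H^2(\mathbb Z[1/p],\mathbb Z_p(n))/p\cong C^{(p-n)}/p.\tag{11}$$

**Theorem 3.** *For every odd $n\ge3$, $\operatorname{card}K_{2n-2}(\mathbb Z)\le20^{n^3}$.*

*Proof.* When $n$ is odd, this group has odd order by the theorem of Rognes and Weibel ([W], VI.9–10). By (11) it has no $3$- or $5$-torsion, since these primes are regular. We apply Theorem 2 with $f=c^3$. q.e.d.

**Theorem 4.**

i) *For every odd $n\ge3$,*
$$\prod_p\operatorname{card}\big(C^{(p-n)}/p\big)\le20^{n^3}.$$
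*In particular, $C^{(p-n)}=0$ as soon as $p>20^{n^3}$.*

ii) *Let $\varepsilon(p)$ be any function tending to zero. The primes $p$ such that $C^{(p-n)}=0$ for all odd $n$ with $3\le n\le\varepsilon(p)\,p^{1/4}$ have density one.*

*Proof.* Assertion i) follows from (11) and Theorem 3.

Consider the primes $p$ such that $C^{(p-n)}\ne0$ for some odd $n$ with $3\le n\le y$. By i), the sum of their logarithms is at most $3y^4$. So at most $6y^4/\log x$ of them lie between $\sqrt x$ and $x$. This number is $o(x/\log x)$ when $y=o(x^{1/4})$, which proves ii). q.e.d.

A count of the same kind, applied to Bernoulli numbers, is made in [C+].

**4.3.** These results do not decide the Vandiver conjecture, which amounts to $K_{2n-2}(\mathbb Z)=0$ for all odd $n\ge3$. Nor do they reach the bound $\exp(O(n\log n))$ that Bernoulli numbers give for even $n$. Our exponent $3$ comes from a presentation with about $n^2$ generators and with coefficients exponential in $n$, and we have not been able to lower it.

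Soulé conjectured ([S2], 5.1) that, for number fields of fixed degree, the logarithm of the order of the torsion in $K_m$ is bounded by a power of $m$ times the logarithm of the discriminant. For abelian fields, even $m$, and away from $2$, $3$ and $5$, Theorem 2 gives the predicted growth in $m$. It does not give the predicted dependence on the discriminant.
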